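# Newman's theorem and the Hilbert–Smith theorem at large scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a uniformly contractible Riemannian manifold of bounded geometry. Suppose that $M$ is nonpositively curved, or coarsely embeds in Hilbert space, or is the universal cover of a closed manifold whose fundamental group has a dual Dirac morphism. We prove that a group quasi-acting on $M$ with small orbits on one large ball has uniformly bounded orbits everywhere. It follows that the isometry group of every proper metric space coarsely equivalent to $M$ is compact-by-Lie. In particular, every compactly generated locally compact group quasi-isometric to a connected Lie group is compact-by-Lie.

## 1. Introduction

Newman's theorem [Ne] says that a finite group acting nontrivially on a connected manifold cannot have arbitrarily small orbits on a given open set. The Hilbert–Smith conjecture says that a locally compact group acting faithfully on a connected manifold is a Lie group. It was proved in dimension three by Pardon [Pa] and in all dimensions in the recent preprint [OA]. We prove large-scale versions of both statements.

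For $L\ge1$, an *$L$-quasi-action* of a group $G$ on a metric space $Y$ is a family of maps $y\mapsto gy$ with
$$1y=y,\qquad d(gx,gy)\le L\,d(x,y)+L,\qquad d(g(hy),(gh)y)\le L .$$
Following Hambleton and Savin [HS], put
$$Y^G_r=\{y: d(gy,y)\le r\text{ for all }g\in G\}.$$

Let $M$ be a complete Riemannian manifold of bounded geometry, meaning positive injectivity radius and bounds on the curvature and its derivatives. Suppose that $M$ is uniformly contractible: each ball of radius $t$ contracts in a concentric ball whose radius depends only on $t$. We call $M$ *admissible* if at least one of the following holds.

* **(a)** $M$ has nonpositive sectional curvature.
* **(b)** $M$ coarsely embeds in Hilbert space. This holds if $M$ has finite asymptotic dimension.
* **(c)** $M$ is the universal cover of a closed Riemannian manifold whose fundamental group has a dual Dirac morphism (a $\gamma$-element).

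**Theorem A (coarse Newman theorem).** *Let $M$ be admissible and $L\ge 1$. There is a constant $D$, and for every $r$ a radius $R$, such that for every $L$-quasi-action of any group $G$ on $M$,*
$$M^G_r\text{ contains a ball of radius }R\quad\Longrightarrow\quad M^G_D=M .$$

The constants do not depend on $G$, and $D$ does not depend on $r$.

**Theorem B (coarse Hilbert–Smith theorem).** *Let $Y$ be a proper metric space coarsely equivalent to an admissible manifold. Then $\operatorname{Isom}(Y)$ has a compact normal subgroup $W$, with orbits of uniformly bounded diameter, such that $\operatorname{Isom}(Y)/W$ is a Lie group.*

Lie groups may be disconnected or discrete. No cocompactness is assumed, and nothing is assumed about the local structure of $Y$.

**Corollary C.**

1. *A compactly generated locally compact group quasi-isometric to an admissible manifold is compact-by-Lie. In particular, this holds if it is quasi-isometric to a connected Lie group.*
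2. *If a connected locally finite graph is quasi-isometric to an admissible manifold, then its automorphism group is compact-by-discrete.*
3. *A torsion-free finitely generated group quasi-isometric to an admissible manifold has finite index in the automorphism group of each of its locally finite Cayley graphs.*

For example, the fundamental group of every closed nonpositively curved manifold is graphically discrete in the sense of [MSSW]. So is the fundamental group of a closed smooth aspherical manifold, whenever that group has finite asymptotic dimension.

### Earlier results

Hambleton and Savin [HS] developed coarse Smith theory for a fixed finite $p$-group, assuming that the sets $Y^G_r$ stabilize coarsely. Their theory does not give bounds that are uniform in the group, and Theorem B needs such bounds.

Statements like Corollary C were known in the following cases:

* groups and vertex-transitive graphs of polynomial growth (Trofimov [Tr], Losert [Lo]);
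* envelopes of cocompact lattices in semisimple Lie groups (Furman [Fu], Bader–Furman–Sauer [BFS]);
* totally disconnected cocompact envelopes of closed aspherical 3-manifold groups (Margolis–Shepherd–Stark–Woodhouse [MSSW]) and of polycyclic groups (Le Boudec [LB]);
* hyperbolic groups with sphere boundary. Here the problem reduces to the Hilbert–Smith conjecture on the boundary [Mj, BFS, MSSW], so [OA] now settles it in every dimension.

To my knowledge, Corollary C was open both for closed nonpositively curved manifolds and for groups quasi-isometric to connected Lie groups. The topological theorem does not apply directly, because quasi-isometries need not extend to a boundary sphere.

I do not prove the theorems for all uniformly contractible manifolds, or for abstract Poincaré duality groups. Conditions (a)–(c) are used only in Proposition 2.1.

### Method

We replace the group by $\mathbb Z/N$ on a large region and construct an equivariant signature class there, with estimates independent of $N$. We pair it with the graded tensor product of the $N$ translates of a slowly varying Bott field. With the normalization $N^{-1/2}$, this product varies as slowly as a single factor. This is the main new device.

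If the Bott field is centred where the orbits are small, the character of the index is a nonzero multiple of $N^{\dim M/2}$ at a generator. If it is centred at a point that the generator moves far, the index is zero. Homotopy invariance gives a contradiction.

The idea of using signatures and characters against small group actions comes from [OA], although no result of that paper is used. Pairing with slowly varying bundles goes back to [GL, CGM]. The tensor power formula is Atiyah's [At], and the Bott–Dirac operator in §6 is used in the spirit of [HKT, Yu].

## 2. Bott fields and their tensor powers

Replacing $M$ by $M\times\mathbb R$ preserves admissibility, and quasi-actions extend trivially over the new factor. So we assume that $n=\dim M$ is even and positive, and we orient $M$. As $M$ is contractible, the map
$$\deg:K^0_c(M)\to\mathbb Z,\qquad \deg\beta=\langle\operatorname{ch}\beta,[M]\rangle,$$
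is an isomorphism.

A *graded space* is a finite-dimensional $\mathbb Z/2$-graded Hermitian space $E$. Write $\gamma$ for its grading operator and $\operatorname{Odd}(E)$ for its odd self-adjoint operators. Let $\theta(t)=\max(-1,\min(1,2t))$. For $T\in\operatorname{Odd}(E)$ define projections
$$\operatorname{pr}(T)=\tfrac12\bigl(1+\gamma\cos\pi\theta(T)+\sin\pi\theta(T)\bigr),\qquad Q_0=\tfrac12(1-\gamma).$$
Then $\operatorname{pr}(T)=Q_0$ if $T^2\ge\frac14$. There is a nondecreasing function $\omega$, independent of $E$, with $\omega(\delta)\to0$ as $\delta\to 0$ and
$$\|\operatorname{pr}(T)-\operatorname{pr}(T')\|\le\omega(\|T-T'\|).$$
To see this, approximate the functions $1+\cos\pi\theta$ and $\sin\pi\theta$ in $C_0(\mathbb R)$ by polynomials in $(t\pm i)^{-1}$.

Let $O\subset M$ be open, and let $T:O\to\operatorname{Odd}(E)$ be continuous and invertible off a compact subset. The complex $T:E^+\to E^-$ defines a class $[T]\in K_c^0(O)$, which we extend by zero to $M$. If $T^2\ge\frac14$ off a compact subset, then $[T]=[\operatorname{pr}(T)]-[Q_0]$.

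Call an operator-valued function $T$ on $M$ *$\varepsilon$-slow* if
$$\|T(x)-T(y)\|\le\varepsilon\,(d(x,y)+1)\quad\text{for all }x,y.$$
Balls $B(y,t)$ are closed.

**Proposition 2.1 (Bott fields).** *There is a function $b:(0,1]\to(0,\infty)$ with the following property. Let $y_0,y_1\in M$ and $0<\varepsilon_0\le\varepsilon_1\le1$, and put $B_i=B(y_i,b(\varepsilon_i))$. There is a compact set $F\supset B_0\cup B_1$ such that, for every bounded open $O\supset F$, there are a graded space $E$ and a continuous family $T_\tau:M\to\operatorname{Odd}(E)$, $\tau\in[0,1]$, satisfying:*

1. *each $T_\tau$ is $\varepsilon_1$-slow, and $T_\tau^2\ge1$ on $O\setminus F$;*
2. *for $i=0,1$, the field $T_i$ is $\varepsilon_i$-slow, and $T_i^2\ge1$ on $O\setminus B_i$;*
3. *$\deg[T_0|_O]\ne0$.*

We prove this in §6.

Now let $G=\mathbb Z/N$, with generator $\zeta=1+N\mathbb Z$. Let $\widehat E$ be the graded tensor product of copies of $E$ indexed by $G$. The group $G$ permutes the factors, with the Koszul signs. Write $a^{(h)}$ for an operator $a$ acting in the factor $h$, so that $k\,a^{(h)}k^{-1}=a^{(h+k)}$. For a tuple $a=(a_h)_{h\in G}$ in $\operatorname{Odd}(E)$, put
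$$\Theta(a)=N^{-1/2}\sum_{h\in G}a_h^{(h)}\in\operatorname{Odd}(\widehat E).$$

**Lemma 2.2.**

1. *$\|\Theta(a)-\Theta(a')\|\le\max_h\|a_h-a'_h\|$.*
2. *If $a_h^2\ge1$ for at least half of the indices $h$, then $\operatorname{pr}(\Theta(a))=Q_0$.*
3. *Let $T:O\to\operatorname{Odd}(E)$ be continuous and invertible off a compact subset. The field $T^\otimes=\Theta(T,\dots,T)$ commutes with $G$. Its restrictions $T^\otimes_\chi$ to the isotypic subspaces of $\widehat E$ satisfy*
$$\sum_\chi\chi(\zeta)\deg[T^\otimes_\chi]=N^{n/2}\deg[T].$$

*Proof.* Odd operators in different factors anticommute, so
$$\Theta(a)^2=\frac1N\sum_h(a_h^2)^{(h)}.$$
This gives (2), and it gives (1) because $\Theta$ is linear.

The field $T^\otimes$ represents the $N$-th tensor power of the complex $T$, with its cyclic symmetry. By Atiyah [At, §§1–2], evaluating this equivariant class at an $N$-cycle gives the Adams operation $\psi^N[T]$. That operation multiplies the degree-$n$ component of the Chern character by $N^{n/2}$. ∎

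## 3. A uniform index pairing

Fix a triangulation of $M$ of bounded geometry [Att]. Let $X\subset M$ be the set of barycentres of its simplices. Balls of a given radius in $X$ have uniformly bounded cardinality.

To obtain uniform constants we treat all quasi-actions at once. A *system* is a family, indexed by a set $J$, of the following data:

* a set $Z_j$ with a pseudometric, and a finite abelian group $G_j$ acting on it isometrically;
* an invariant subset $\Omega_j\subset Z_j$;
* a 1-Lipschitz map $\pi_j:Z_j\to X$ whose fibres meet $\Omega_j$ in sets of diameter bounded independently of $j$.

Let $\Omega_j(s)$ be the set of points whose $s$-ball lies in $\Omega_j$. A family $a=(a_j)$ of operators on $\ell^2(Z_j)$ is *controlled* if $\sup_j\|a_j\|<\infty$ and there is $t$, independent of $j$, such that
$$a_j(z,z')=0\quad\text{whenever } d(z,z')>t\text{ and at least one of }z,z'\text{ lies in }\Omega_j(t).$$
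Controlled families form a $*$-algebra. Since $a_j1_{\Omega_j(s+t)}=1_{\Omega_j(s)}a_j1_{\Omega_j(s+t)}$, the formula
$$|a|=\lim_{s\to\infty}\sup_j\|a_j1_{\Omega_j(s)}\|$$
defines a C\*-seminorm. Let $A$ be the Hausdorff completion, and let $A^G$ be the closure of the equivariant families. Averaging over the groups $G_j$ is a conditional expectation $A\to A^G$.

The one-member system with $Z=\Omega=X$ and trivial group gives the uniform Roe algebra $C_u^*(X)$.

An *$s$-test* consists of an index $j$, a finite-dimensional unitary representation $E$ of $G_j$, an invariant projection $Q_0$ on $E$, and an equivariant function $Q$ from $Z_j$ to the projections on $E$, such that:

* $Q-Q_0$ is supported on a finite subset of $\Omega_j(s)$;
* $\|Q(z)-Q(z')\|\le1/s$ whenever $d(z,z')\le s$.

An $s$-test is also an $s'$-test for $s'\le s$.

An *almost projection* is a self-adjoint matrix $p$ of equivariant controlled families that lies within distance less than $1/100$ of a projection over $A^G$. Every class in $K_0(A^G)$ is represented by a formal difference of two almost projections.

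**Lemma 3.1.** *A representative of $\xi\in K_0(A^G)$ determines, for some $s$, a virtual representation $\langle\xi,Q\rangle$ of $G_j$ for each $s$-test $Q$. It has the following properties.*

1. *It is zero if $Q=Q_0$.*
2. *It is the same for two $s$-tests with the same $j,E,Q_0$ and $\sup_z\|Q(z)-Q'(z)\|\le1/10$.*
3. *Two representatives of $\xi$ give the same values on all $s'$-tests, for $s'$ sufficiently large.*

*Proof.* Put $W=Q-Q_0$. We first show that, for each controlled family $a$,
$$\|[a_j,W]\|=O(1/s)\quad\text{uniformly over all $s$-tests.}\tag{3.1}$$
For $s\ge2t$ the commutator is unchanged if we compress $a_j$ to $\Omega_j(t)$, where it has propagation at most $t$. Up to an error $1/s$, we may replace $W$ by a function that is constant on each fibre of $\pi_j|_{\Omega_j}$. The commutator is then a block matrix indexed by $X$. Each row and column has boundedly many nonzero blocks, and for large $s$ each block has norm at most $\|a_j\|/s$. This proves (3.1).

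For an almost projection $p$, put
$$Q^p=Q_0+\tfrac12(p_jW+Wp_j).$$
This is an equivariant self-adjoint finite-rank perturbation of $Q_0$. The operator $p_j$ commutes with $Q_0$, and $Q_0W+WQ_0+W^2=W$. Hence
$$(Q^p)^2-Q^p=(p_j^2-p_j)W^2+O(1/s).$$
For large $s$ this has norm less than $1/50$, so the spectrum of $Q^p$ misses $[\frac1{10},\frac9{10}]$.

Let $\operatorname{ind}(p,Q)$ be the equivariant relative index of the projections $1_{(1/2,\infty)}(Q^p)$ and $Q_0$. That is, it is the index of $Q_0$ as a map from the range of the first to the range of the second. It is unchanged by an equivariant self-adjoint finite-rank perturbation of $Q^p$ of norm less than $2/5$, since the spectrum avoids $1/2$ along the straight segment.

If $(p,p')$ represents $\xi$, define
$$\langle\xi,Q\rangle=\operatorname{ind}(p,Q)-\operatorname{ind}(p',Q).$$
Property (1) is clear. Property (2) holds because $\|p_j1_{\Omega_j(s)}\|\le2$ for large $s$. For (3), note that $\operatorname{ind}$ is additive under block sums and vanishes for $p=0$. A homotopy of projections can be replaced by a finite chain of almost projections with consecutive distances less than $1/10$. For large $s$, consecutive terms give the same index. ∎

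### The signature

Let $C_*$ be the simplicial chain complex of $M$. Its $\ell^2$-completion is $\ell^2(X)$. Using the projections onto the different degrees, we regard it as a complex of finitely generated projective $C_u^*(X)$-modules.

Let $\Delta:C_*\to C_*\otimes C_*$ be the symmetrized Alexander–Whitney diagonal. The locally finite cycle $\Delta[M]$, viewed as a matrix, is a symmetric chain map $\Phi:C^{n-*}\to C_*$. We use the following published results.

* **(P1)** [HR1] Let $P_*$ be a complex of finitely generated projective modules over a unital C\*-algebra, in degrees $0,\dots,n$. Let $\Psi:P^{n-*}\to P_*$ be a symmetric chain equivalence. This *Poincaré complex* has a signature in $K_0$ of the algebra. The signature is natural under $*$-homomorphisms, and is invariant under chain equivalences $f$ with $f\Psi f^*\simeq\Psi'$.
* **(P2)** [HR2, §§3–5] The pair $(C_*,\Phi)$ is a Poincaré complex over $C_u^*(X)$. Its signature $\sigma\in K_0(C_u^*(X))$ maps to the coarse index of the signature operator $\mathcal D$ in the K-theory of the Roe algebra $C^*(M)$.
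* **(P3)** [BS] Idempotents split in the homotopy category of bounded complexes of finitely generated projective modules over a ring.

In (P3), a summand of a complex in degrees $0,\dots,n$ can be taken in the same degrees, by splitting off contractible pieces at both ends.

**Lemma 3.2.** *The following holds for all large $s$. Let $Q$ be a continuous field of projections on $M$, equal to a constant $Q_0$ off a compact set, with $\|Q(x)-Q(y)\|\le1/s$ whenever $d(x,y)\le s$. Then*
$$\langle\sigma,Q|_X\rangle=c_n\deg([Q]-[Q_0]),\qquad c_n=\pm2^{n/2}.$$

*Proof.* The formula for $Q^p$ makes sense for operators of finite propagation on the space of $L^2$ forms. If $p-p'$ is locally compact, then $Q^p-Q^{p'}$ is compact, so their spectral projections have a relative index. Cut $M$ into uniformly bounded Borel pieces indexed by $X$. The proof of Lemma 3.1 then gives a pairing with $K_0(C^*(M))$, independent of representatives for large $s$. It agrees with the pairing on $X$, because a finite-propagation isometry from $\ell^2(X)$ to the $L^2$ forms intertwines the two actions of $Q$ up to $O(1/s)$.

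By (P2), the image of $\sigma$ is represented by the pair $(\operatorname{pr}(\mathcal D/t),\frac12(1-\gamma))$ for every $t\ge1$, where $\gamma$ is the signature grading. These pairs are norm continuous in $t$. By finite propagation speed, they are uniformly approximable by operators of propagation $O(1/t)$. So for one sufficiently large $s$, the pairing is defined for all $t\ge 1$ and is independent of $t$.

As $t\to\infty$ it becomes the usual pairing of the K-homology class $[\mathcal D]$ with $[Q]-[Q_0]$; see [WY, Chapters 8–9]. The Atiyah–Singer formula gives the stated value, since the Pontryagin classes of $M$ vanish. ∎

## 4. The equivariant signature of a quasi-action

It suffices to prove Theorem A for $\mathbb Z$, and to bound the displacement of its generator. Indeed, each $g\in G$ gives a quasi-action of $\mathbb Z$ through $m\mapsto g^m$. By composing with a nearest-point map and enlarging $L$, we may also assume that the quasi-action is on $X$.

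So from now on a quasi-action is an $L$-quasi-action $(g_m)_{m\in\mathbb Z}$ on $X$. We write
$$X_r=\{x:d(g_mx,x)\le r\text{ for all }m\}.$$
Unless stated otherwise, constants depend only on $M$, its triangulation and $L$.

### 4.1. Chain maps

Identify simplices with their barycentres. A real linear map on chains is *carried* by a map $f:X\to X$, with constant $c$, if its matrix entries are bounded by $c$ and it sends each simplex $x$ to a chain supported within $c$ of $f(x)$.

For a coarsely Lipschitz $f$, the method of acyclic carriers gives the following facts, with constants depending only on the given ones.

* There is an augmentation-preserving chain map carried by $f$.
* If two augmentation-preserving chain maps are carried by $f$ on a subcomplex, then they are homotopic there by a homotopy carried by $f$.

Both follow by induction on dimension, filling one reduced cycle at a time. Uniform contractibility bounds the support of the filling. Its coefficients can be bounded too, because subcomplexes of a given diameter have only finitely many isomorphism types. The same facts hold for maps into $C_*\otimes C_*$, the chain complex of $M\times M$. We extend homotopies defined on a subcomplex by zero.

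For each quasi-action, choose chain maps $\rho_m$ carried by $g_m$ as above. The maps $g_m$ are uniformly finite-to-one, so operators carried by them are uniformly bounded on $\ell^2(X)$. Call the quasi-action *oriented* if $\rho_m[M]=[M]$ for all $m$.

**Lemma 4.1.**

1. *For each $r$ there is $R_0(r)$ such that the quasi-action is oriented whenever $X_r$ contains a ball of radius $R_0(r)$.*
2. *If it is oriented, then $\rho_m\Phi\rho_m^*\simeq\Phi$ by homotopies of uniformly bounded norm and propagation.*

*Proof.* (1) On the largest subcomplex contained in $X_r$, there is a homotopy $H$ between $\rho_m$ and $1$, carried by the identity with a constant depending on $r$. The operator $\rho_m-1-\partial H-H\partial$ kills this subcomplex. It sends any other simplex $x$ to a chain near $\{x,g_mx\}$.

Suppose that $X_r$ contains a large ball about $y$. Then both $x$ and $g_mx$ are far from $y$, because $d(x,y)\le L\,d(g_mx,y)+2L+r$. So near $y$ we have $\rho_m[M]=[M]+\partial H[M]=[M]$, as there are no $(n+1)$-simplices. Every locally finite $n$-cycle is a multiple of $[M]$, so $\rho_m[M]=[M]$.

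(2) The chain maps $(\rho_m\otimes\rho_m)\Delta$ and $\Delta\rho_m$ are both carried by $x\mapsto(g_mx,g_mx)$. Let $H$ be a carried homotopy between them. Then
$$(\rho_m\otimes\rho_m)\Delta[M]-\Delta[M]=\partial H[M].$$
The chain $H[M]$ has uniformly bounded coefficients and lies uniformly near the diagonal. Viewed as a matrix, it is the required homotopy. ∎

### 4.2. The systems

Let $J$ be the set of all pairs $j$ consisting of an oriented quasi-action and an integer $N\ge2$. Put $G_j=\mathbb Z/N$. For $k\in G_j$ with representative $\bar k\in\{0,\dots,N-1\}$, write $kx=g_{\bar k}x$ and $\rho(k)=\rho_{\bar k}$. Let
$$X^j=\{x:d(g_Nx,x)\le2L\}.$$
With $L_1=2L^2+3L$, the quasi-action axioms give
$$d(k(lx),(k+l)x)\le L_1\qquad(k,l\in G_j,\ x\in X^j).\tag{4.1}$$

Put $Z_j=G_j\times X$ and $\Omega_j=G_j\times X^j$. Define $\pi_j(k,x)=kx$ and
$$d((k,x),(l,y))=\max_{h\in G_j}d((h+k)x,(h+l)y).$$
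Translation of the first coordinate is an isometric action, and $\pi_j$ is 1-Lipschitz. By (4.1),
$$d\bigl((l,x),(k,(l-k)x)\bigr)\le L_1\qquad(x\in X^j).\tag{4.2}$$
Taking $k=0$ shows that the fibres of $\pi_j|_{\Omega_j}$ have diameter at most $2L_1$. So this is a system. Its algebras are denoted by $A$ and $A^G$.

Write an operator on $\ell^2(Z_j)$ as a block matrix $(a_{kl})$ indexed by $G_j$. *A uniformly bounded family is controlled if $a_{kl}$ sends each $x$ to a chain uniformly near $(l-k)x$.* To check this, consider a nonzero entry from $(l,x)$ to $(k,x')$. If $x\in X^j$, the two points are at bounded distance by (4.2). If $x'\in X^j$, put $m=\overline{l-k}$. Then $x$ is near $g_{-m}x'$, which is near $g_{N-m}x'$. So $x$ is near $(k-l)x'$, and (4.2) applies with the roles reversed.

For $r\ge0$, the *$r$-system* has the same spaces and groups, but the smaller regions
$$\Omega^r_j=G_j\times(X^j\cap X_r).$$
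Denote its equivariant algebra by $A_r^G$. The identity on families induces a $*$-homomorphism $A^G\to A_r^G$.

For $x\in X_r$ we have $d((l,x),(k,x'))\le2r+L\,d(x,x')+L$. So a uniformly bounded family whose blocks have uniformly bounded propagation in $X$ is controlled for the $r$-system. In particular, let $\Pi$ be the projection of $\ell^2(G_j)$ onto the constants. Then $a\mapsto\Pi\otimes a$ is a $*$-homomorphism $C_u^*(X)\to A_r^G$. Write $\Pi\otimes\sigma$ for the image of $\sigma$.

**Proposition 4.2.** *There is a class $\widehat\sigma\in K_0(A^G)$ whose image in $K_0(A_r^G)$ is $\Pi\otimes\sigma$ for every $r$.*

*Proof.* Regard $\widehat C=\ell^2(G_j)\otimes C_*$ as a complex of finitely generated projective $A^G$-modules. Regard $C_*$, placed on the sheet $\{0\}\times X$, as such a complex over $A$. Define chain maps
$$e:\widehat C\to\widehat C,\qquad i:C_*\to\widehat C,\qquad q:\widehat C\to C_*$$
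by the blocks
$$e_{kl}=N^{-1}\rho(l-k),\qquad i_{k0}=N^{-1/2}\rho(-k),\qquad q_{0l}=N^{-1/2}\rho(l).$$
Their norms are at most $\sup\|\rho(k)\|$. So they are controlled, and $e$ is equivariant.

By (4.1), $\rho(k)\rho(l)\simeq\rho(k+l)$ on the largest subcomplex in $X^j$, through a homotopy carried by $x\mapsto(k+l)x$. Also $\rho(0)\simeq1$. Inserting these homotopies in the blocks gives
$$e^2\simeq e\ \text{ over }A^G,\qquad qi\simeq1\ \text{ and }\ iq\simeq e\ \text{ over }A.$$
For example, the $(k,l)$ block of the first homotopy is $N^{-2}$ times a sum of $N$ uniformly bounded operators, and it depends only on $l-k$. So that homotopy is equivariant and controlled. The homotopy identities hold on all columns in $\Omega_j(s)$ for a fixed large $s$, and therefore hold in $A$. Lemma 4.1(2) also gives
$$q(1\otimes\Phi)q^*=\frac1N\sum_l\rho(l)\Phi\rho(l)^*\simeq\Phi .$$

By (P3), there are a complex $P_*$ over $A^G$ and chain maps $u:P_*\to\widehat C$ and $v:\widehat C\to P_*$ with $vu\simeq1$ and $uv\simeq e$. Put
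$$\Psi=v(1\otimes\Phi)v^*.$$
This map is symmetric. Over $A$, the map $vi$ is a chain equivalence with inverse $qu$. Since $v\simeq viq$, we have $\Psi\simeq(vi)\Phi(vi)^*$. So the mapping cone of $\Psi$ is contractible over $A$. Applying the conditional expectation to a contraction shows that it is contractible over $A^G$. Thus $(P_*,\Psi)$ is a Poincaré complex over $A^G$. Let $\widehat\sigma$ be its signature.

On the largest subcomplex in $X_r$, every $\rho(k)$ is homotopic to the identity, with constants depending on $r$. Hence $e\simeq\Pi$ over $A_r^G$. It follows that $v\Pi:\Pi\widehat C\to P_*$ is a chain equivalence with inverse $\Pi u$, and that $v\simeq v\Pi$. So $\Psi\simeq(v\Pi)(\Pi\otimes\Phi)(v\Pi)^*$. Now apply (P1). ∎

## 5. Proof of Theorem A

**The constants.** Fix representatives of $\widehat\sigma$ and $\sigma$. Choose $s_1\ge1$ so that the pairing with $\widehat\sigma$ is defined on $s_1$-tests and satisfies Lemma 3.1(1) and (2) there. Choose $\varepsilon_1\in(0,1]$ with $\omega(\varepsilon_1(s_1+1))\le1/s_1$, and put
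$$D=(L+1)\,b(\varepsilon_1)+L+L_1 .$$

Now fix $r$. By Proposition 4.2 and Lemma 3.1(3), there is $s_0\ge\max(s_1,10)$ such that
$$\langle\widehat\sigma,Q\rangle=\langle\Pi\otimes\sigma,Q\rangle\quad\text{for every $s_0$-test $Q$ of the $r$-system.}\tag{5.1}$$
Take $s_0$ large enough for Lemma 3.2 as well. Choose $\varepsilon_0\in(0,\varepsilon_1]$ with $\omega(\varepsilon_0(s_0+r+1))\le1/s_0$, and put
$$R=\max\bigl(R_0(r),\ b(\varepsilon_0)+s_0+r+L\bigr).$$

Suppose, for a contradiction, that for some quasi-action there are $y_0,y_1\in X$ with
$$X\cap B(y_0,R)\subset X_r\qquad\text{and}\qquad d(g_1y_1,y_1)>D.$$
The quasi-action is oriented, by Lemma 4.1. Since $y_0$ has a bounded orbit, so does every bounded set.

**Step 1: a finite cyclic group.** Take $B_0,B_1,F$ from Proposition 2.1. Let
$$V=\{x\in X: d(g_mx,F)\le s_0\text{ for some }m\in\mathbb Z\}.$$
This set is finite, because $x$ lies within $L$ of $g_{-m}(g_mx)$. Choose a bounded open set $O$ containing all the sets $g_mV$ and the closed $(s_0+r)$-neighbourhood of $F$. Let $T_\tau$ be the family that Proposition 2.1 provides for $O$.

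There are only finitely many maps $g_m|_V$. So $g_m|_V=g_{m+N}|_V$ for some $m$ and some $N\ge2$. Applying $g_{-m}$ gives $d(g_Nx,x)\le2L$ on $V$. The quasi-action and $N$ therefore define an index $j\in J$ with $V\subset X^j$. Write $G=G_j$.

**Step 2: a path of tests.** For $(k,x)\in G\times V$, put
$$\widehat T_\tau(k,x)=N^{-1/2}\sum_{h\in G}T_\tau\bigl((k-h)x\bigr)^{(h)}.$$
This field is exactly equivariant. By Lemma 2.2(1) and the definition of the pseudometric,
$$\|\widehat T_\tau(z)-\widehat T_\tau(z')\|\le\varepsilon_1(d(z,z')+1).$$

Let $\widehat Q_\tau=\operatorname{pr}(\widehat T_\tau)$ on $G\times V$, and $\widehat Q_\tau=Q_0$ elsewhere. By Lemma 2.2(2), it equals $Q_0$ outside
$$S=\{(k,x):hx\in F\text{ for some }h\in G\}.$$
The $s_0$-neighbourhood of $S$ lies in $G\times V\subset\Omega_j$. Hence the fields $\widehat Q_\tau$ form a continuous path of $s_1$-tests. By Lemma 3.1(2),
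$$\langle\widehat\sigma,\widehat Q_0\rangle=\langle\widehat\sigma,\widehat Q_1\rangle.\tag{5.2}$$

**Step 3: the right side of (5.2) is zero.** Let $x\in V$. If $hx$ and $(h+1)x$ both lay in $B_1$, then (4.1) would give
$$d(g_1y_1,y_1)\le d(g_1y_1,g_1(hx))+d(g_1(hx),(h+1)x)+d((h+1)x,y_1)\le D,$$
contrary to our assumption. So $hx\in O\setminus B_1$ for at least half of the elements $h\in G$. Lemma 2.2(2) shows that $\widehat Q_1$ is the constant field $Q_0$, so its pairing vanishes.

**Step 4: the left side of (5.2) is not zero.** Let $Q^\otimes=\operatorname{pr}(T_0^\otimes)$ on $O$, extended to $M$ by $Q_0$. This field commutes with $G$ and equals $Q_0$ outside $B_0$. It satisfies
$$\|Q^\otimes(x)-Q^\otimes(x')\|\le1/s_0\qquad\text{whenever }d(x,x')\le s_0+r.$$

Regard it as the field $(k,x)\mapsto Q^\otimes(x)$ on $Z_j$. Suppose that $x\in B_0$ and $d((k,x),(l,x'))\le s_0$. Then $x'\in V$, since $(k,x)\in S$. Also $d((k-l)x,x')\le s_0$, so $d(x,x')\le s_0+r$ and $x'\in X_r$. Thus $Q^\otimes$ is an $s_0$-test of the $r$-system.

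We claim that $\|\widehat Q_0(k,x)-Q^\otimes(x)\|\le1/10$ everywhere.

* If $x\notin V$, both fields equal $Q_0$.
* If $x\in V\cap B(y_0,R)$, then $\|\widehat T_0(k,x)-T_0^\otimes(x)\|\le\varepsilon_0(r+1)$ by Lemma 2.2(1). The claim follows from the choice of $\varepsilon_0$.
* If $x\in V\setminus B(y_0,R)$, then no $hx$ lies in $B_0$. Otherwise, applying $g_{-\bar h}$ would give $d(x,y_0)\le L+r+b(\varepsilon_0)\le R$. So both fields equal $Q_0$.

By Lemma 3.1(2) and (5.1), $\langle\widehat\sigma,\widehat Q_0\rangle=\langle\Pi\otimes\sigma,Q^\otimes\rangle$.

To compute the latter, split $\ell^2(G)$ into the constants and their orthogonal complement. On the complement, the operator $(Q^\otimes)^{\Pi\otimes p}$ of Lemma 3.1 equals $Q_0$. On the constants it is the operator $(Q^\otimes|_X)^p$, and $G$ acts only through $\widehat E$. Decomposing $\widehat E$ into isotypic subspaces and applying Lemma 3.2 gives
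$$\langle\widehat\sigma,\widehat Q_0\rangle=c_n\sum_\chi\deg\bigl[(T_0|_O)^\otimes_\chi\bigr]\,\chi .$$
By Lemma 2.2(3), the value of this character at $\zeta$ is
$$c_nN^{n/2}\deg[T_0|_O]\ne0.$$
This contradicts (5.2) and Step 3. So Theorem A follows from Proposition 2.1. ∎

## 6. Construction of Bott fields

We prove Proposition 2.1. Let $\mathbb S=\Lambda^*\mathbb C^{n/2}$, with Clifford multiplication $\operatorname{cl}:\mathbb R^n\to\operatorname{Odd}(\mathbb S)$, so that $\operatorname{cl}(v)^2=|v|^2$. If $f:O\to\mathbb R^n$ has compact zero set, then $\deg[\operatorname{cl}f]$ is, up to sign, the degree of $f$ at $0$.

In cases (a) and (b), let $y_\tau$ be a geodesic from $y_0$ to $y_1$, and put $\varepsilon_\tau=(1-\tau)\varepsilon_0+\tau\varepsilon_1$. The function $b$ will be nonincreasing, and $F$ will be the closed $b(\varepsilon_0)$-neighbourhood of the geodesic.

### Case (a): nonpositive curvature

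Identify the tangent spaces along $y_\tau$ with $\mathbb R^n$ by parallel transport. The maps $\exp_{y_\tau}^{-1}$ are 1-Lipschitz diffeomorphisms, and $|\exp_{y_\tau}^{-1}x|=d(x,y_\tau)$. Take $b(\varepsilon)=1/\varepsilon$ and
$$T_\tau(x)=\varepsilon_\tau\operatorname{cl}(\exp_{y_\tau}^{-1}x).$$

### Case (b): coarse embeddings

Let $\varphi:M\to H$ be a coarse embedding in a real Hilbert space. By extending $\varphi|_X$ affinely over the barycentric subdivision and rescaling, we may assume that $\varphi$ is 1-Lipschitz.

**A map back to $M$.** There are a continuous map $\kappa:H\to M$ and a continuous nondecreasing function $\eta\ge0$ such that
$$|\xi-\varphi(x)|\le t\quad\Longrightarrow\quad d(\kappa(\xi),x)\le\eta(t).\tag{6.1}$$
To construct $\kappa$, normalize the weights
$$\max\bigl(0,\ d(\xi,\varphi(X))+1-|\xi-\varphi(x')|\bigr),\qquad x'\in X.$$
Locally only finitely many are nonzero, so they define a continuous map from $H$ to the full simplicial complex on $X$. If $|\xi-\varphi(x)|\le t$, the vertices used lie at a distance from $x$ bounded in terms of $t$.

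Now map this complex to $M$, one skeleton at a time, using uniform contractibility. The dimension of a simplex is bounded in terms of the diameter of its vertex set. So the diameter of its image is bounded in those terms too. The composite satisfies (6.1).

By uniform contractibility there is also $\eta_1$ with the following property. A continuous map from an open subset of $M$ to $M$ that moves points by at most $\eta(1)$ is homotopic to the inclusion, with tracks of diameter at most $\eta_1$. Put
$$b(\varepsilon)=\eta(2/\varepsilon+1)+\eta_1+1.$$

**A topological Bott field.** Choose a continuous family $f_\tau:M\to\mathbb R^n$ such that $f_\tau$ vanishes only at $y_\tau$, with local degree one. To construct $f_0$, start with coordinates on a disc about $y_0$. The boundary map to $S^{n-1}$ extends over the complement, because the cohomology of $M$ relative to the disc vanishes. An ambient isotopy then gives $f_\tau$.

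Given $O$, choose a finite-dimensional subspace $H_0\subset H$ such that the orthogonal projection $a(x)$ of $\varphi(x)$ to $H_0$ satisfies $|a(x)-\varphi(x)|\le1$ on $\overline O$. Put $t_\tau=2/\varepsilon_\tau$, so that $2\le t_\tau\le t_0$. Call $(\tau,x)$ *outer* if $x\in\overline O$ and $d(x,y_\tau)\ge b(\varepsilon_\tau)$.

By (6.1), $f_\tau(\kappa\xi)\ne0$ whenever $(\tau,x)$ is outer and $\xi\in H_0$ satisfies $|\xi-a(x)|\le t_\tau$. These pairs $(\tau,\xi)$ form a compact set. On it, approximate a large multiple of $f_\tau\kappa$ by a smooth compactly supported family $w_\tau:H_0\to\mathbb R^n$. We can arrange that on this set $|w_\tau|\ge t_\tau$, and that the segment from $w_\tau$ to $f_\tau\kappa$ avoids zero. Then
$$|\xi-a(x)|^2+|w_\tau(\xi)|^2\ge t_\tau^2\qquad\text{for all outer }(\tau,x)\text{ and all }\xi\in H_0.\tag{6.2}$$

**Making the field slow.** On $L^2(H_0;\Lambda^*H_0\,\widehat\otimes\,\mathbb S)$, consider the odd self-adjoint operators
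$$\mathcal B=\hbar(\mathrm d+\mathrm d^*)+c(\xi),\qquad U_\tau(x)=-c(a(x))+\operatorname{cl}(w_\tau(\xi)),$$
where $c(v)=v\wedge{}+\iota_v$. The Bott–Dirac operator $\mathcal B$ has compact resolvent, and its kernel is spanned by an even Gaussian. The operators $U_\tau(x)$ are bounded, norm continuous in $(\tau,x)$, and 1-Lipschitz in $x$. We have
$$(\mathcal B+U_\tau(x))^2=\hbar^2(\mathrm d+\mathrm d^*)^2+|\xi-a(x)|^2+|w_\tau(\xi)|^2+O(\hbar).$$
The error is a bounded operator, estimated in terms of $\dim H_0$ and the first derivatives of $w_\tau$. Choose $\hbar>0$ so that this estimate is at most 1. By (6.2), for outer $(\tau,x)$,
$$(\mathcal B+U_\tau(x))^2\ge t_\tau^2-1\ge\bigl(\tfrac12t_\tau+\tfrac12\bigr)^2.\tag{6.3}$$

**Passing to finite dimensions.** Let $P$ be the spectral projection of $\mathcal B$ for a large symmetric interval. It is even and has finite rank. For $U=U_\tau(x)$ with $x\in\overline O$, put $U^\mu=(1-\mu)U+\mu PUP$, where $0\le\mu\le1$.

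A unit vector $v$ with $\|(\mathcal B+U^\mu)v\|\le t_0$ satisfies $\|\mathcal Bv\|\le t_0+\sup\|U\|$. So it lies in a compact set that is independent of $P$. On this set $\|(U-PUP)v\|\le\frac12$ for large $P$, uniformly over $[0,1]\times\overline O$. Hence (6.3) gives
$$(\mathcal B+U^\mu)^2\ge t_\tau^2/4\qquad\text{for all outer }(\tau,x)\text{ and all }\mu.\tag{6.4}$$
Let $E$ be the range of $P$, and set
$$T_\tau(x)=\varepsilon_\tau P(\mathcal B+U_\tau(x))P .$$
This field is $\varepsilon_\tau$-slow. Taking $\mu=1$ in (6.4) gives properties (1) and (2) of Proposition 2.1.

**The degree.** The operator $\mathcal B$ is invertible on $E^\perp$. So by (6.4), $[T_0|_O]$ is the compactly supported index of the family $\mathcal B+U_0(x)$.

Replace $w_0(\xi)$ by $w_0(a(x)+\nu(\xi-a(x)))$, and let $\nu$ decrease from 1 to 0. The estimates (6.2) and (6.3) persist. The perturbations are uniformly bounded and strongly continuous, so the compact resolvents vary continuously in norm. Thus the index does not change.

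At $\nu=0$ the operator is $\mathcal B-c(a(x))+\operatorname{cl}(w_0(a(x)))$. Here $\mathcal B-c(a(x))$ is a translate of $\mathcal B$. Its kernels form a trivial line bundle, and it anticommutes with the last term. The index is therefore
$$[\operatorname{cl}(w_0\circ a)]=[\operatorname{cl}(f_0\circ\kappa\circ a)]=[\operatorname{cl}f_0].$$
The last equality holds because $\kappa\circ a$ moves points of $O$ by at most $\eta(1)$, and $b(\varepsilon_0)>\eta_1$. This class has degree $\pm1$.

### Case (c): a dual Dirac morphism

Let $\mathcal K$ denote the compact operators on $\ell^2$. Let $\bar{\mathfrak c}(M)$ be the algebra of bounded continuous functions $M\to\mathcal K$ whose variation on unit balls tends to zero at infinity. The stable Higson corona is $\mathfrak c(M)=\bar{\mathfrak c}(M)/C_0(M,\mathcal K)$. Emerson and Meyer [EM1, EM2] prove that under hypothesis (c) the coarse co-assembly map is an isomorphism. In our setting this says that the boundary map
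$$\partial:K_1(\mathfrak c(M))\to K_c^0(M)$$
is an isomorphism.

Choose $v\in1+\bar{\mathfrak c}(M)$, unitary modulo $C_0(M,\mathcal K)$, with $\partial[v]\ne0$. Fix $o\in M$, and put
$$\lambda_t(x)=\min\bigl(1,\max(0,d(x,o)/t-1)\bigr).$$
For $t=t(\varepsilon)$ sufficiently large, $3\lambda_tv$ is $\varepsilon$-slow, and outside $B(o,2t)$ it has an inverse of norm at most $\frac12$. Let every point of $M$ lie within $\delta$ of the orbit of $o$ under the orientation-preserving deck transformations. Put $b(\varepsilon)=2t(\varepsilon)+\delta$.

For $i=0,1$, choose such a deck transformation taking $o$ to within $\delta$ of $y_i$. Let $v_i$ and $u_i$ be the corresponding translates of $v$ and $3\lambda_{t(\varepsilon_i)}v$. Then $\partial[v_0]=\partial[v_1]$, so $[v_0]=[v_1]$. After adding identity blocks, which changes none of the estimates, there is a norm-continuous path $v_\tau$ from $v_0$ to $v_1$ in $1+\bar{\mathfrak c}(M)$, unitary modulo $C_0(M,\mathcal K)$.

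By compactness of this path there is $t$ such that all the fields $3\lambda_tv_\tau$ are $\varepsilon_0$-slow and have inverses of norm at most $\frac12$ outside $B(o,2t)$. Put $F=B(o,2t)\cup B_0\cup B_1$. Join $u_i$ to $3\lambda_tv_i$ by straight segments, which are constant outside $F$. Concatenating gives a path $u_\tau$ of $\varepsilon_1$-slow fields from $u_0$ to $u_1$, with $\|u_\tau^{-1}\|\le\frac12$ outside $F$.

Each $u_\tau(x)$ is a scalar plus a compact operator. Given $O$, we can therefore choose a finite-rank projection $P$ with $\|[P,u_\tau(x)]\|\le1$ on $[0,1]\times\overline O$. On $E=P\ell^2\oplus P\ell^2$, put
$$T_\tau=\begin{pmatrix}0&Pu_\tau^*P\\ Pu_\tau P&0\end{pmatrix}.$$
Properties (1) and (2) follow. For $P$ sufficiently large, $Pv_0P+(1-P)$ is uniformly close to $v_0$ on $\overline O$. Since $u_0=3v_0$ outside $B_0$, the class $[T_0|_O]$ is then the index of the Fredholm family $v_0$. This index is $\pm\partial[v]\ne0$.

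This completes the proofs of Proposition 2.1 and Theorem A. ∎

## 7. Proofs of Theorem B and Corollary C

We use two classical results.

* **Gleason–Yamabe** [MZ]. In an almost connected locally compact group, every neighbourhood of the identity contains a compact normal subgroup with Lie quotient.
* **Lee–Wu** [LW]. If the elements with relatively compact conjugacy class form an open subgroup of a totally disconnected locally compact group, then that group has a compact open normal subgroup.

*Proof of Theorem B.* The group $G=\operatorname{Isom}(Y)$ is locally compact. Conjugating by a coarse equivalence gives a quasi-action of $G$ on $M$, because $M$ is geodesic. So Theorem A gives constants $D'$ and $R'$ with the following properties. Fix $y\in Y$, and put
$$\Sigma=\{g:d(gx,x)\le D'\text{ for all }x\in Y\},\qquad U=\{g:d(gx,x)\le1\text{ for all }x\in B(y,R')\}.$$

1. Every subgroup contained in $U$ is contained in $\Sigma$.
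2. Every subgroup whose orbits have uniformly bounded diameter is contained in $\Sigma$.

Property (2) uses the fact that $D$ does not depend on $r$. The set $U$ is a neighbourhood of the identity. The set $\Sigma$ is conjugation invariant, and it is compact by the Arzelà–Ascoli theorem.

Let $G^\circ$ be the identity component. By van Dantzig's theorem, $G$ has an open almost connected subgroup $G'$. Choose a compact normal subgroup $H$ of $G'$ with $H\subset U$ and $G'/H$ Lie. Then $G'/HG^\circ$ is Lie and totally disconnected, so $HG^\circ$ is open. By (1), all conjugates of $H$ lie in $\Sigma$. The Lee–Wu theorem therefore gives a compact open normal subgroup of $G/G^\circ$. Its preimage $G_1$ is an open, normal, almost connected subgroup of $G$.

Choose a compact normal subgroup $H_1$ of $G_1$ with $H_1\subset U$ and $G_1/H_1$ Lie. Every $G$-conjugate of $H_1$ is normal in $G_1$ and lies in $\Sigma$. A product of finitely many of these conjugates is thus a subgroup with uniformly bounded orbits. By (2), it lies in $\Sigma$ too.

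Let $W$ be the closure of the union of these products. It is a compact normal subgroup of $G$ contained in $\Sigma$. The group $G/W$ has the open Lie subgroup $G_1/W$, so it is a Lie group. ∎

*Proof of Corollary C.* (1) After dividing by a compact normal subgroup, we may assume that the group $G$ is second countable. It then has a proper left-invariant metric $d$ that defines its topology and is coarsely equivalent to a word metric [CH]. The group $G$ is a closed subgroup of $\operatorname{Isom}(G,d)$, to which Theorem B applies. So $G\cap W$ is compact and $G/(G\cap W)$ is Lie.

A connected Lie group is quasi-isometric to its quotient by a maximal compact subgroup. That quotient is a contractible homogeneous Riemannian manifold, so it is uniformly contractible and has bounded geometry. It has finite asymptotic dimension [CG], so it is admissible.

(2) Apply Theorem B to the vertex set. The automorphism group is totally disconnected, so its Lie quotient is discrete.

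(3) Let $\Gamma$ be the group, and let $W$ be the compact open normal subgroup of the automorphism group given by (2). The $W$-orbits of vertices are finite, and $\Gamma$ permutes them. Since $\Gamma$ acts simply transitively on the vertices, the $W$-orbit of the identity is a finite subgroup of $\Gamma$. It is therefore trivial. So $W$ is trivial and the automorphism group is discrete. Its compact vertex stabilizers are then finite, and their order is the index of $\Gamma$. ∎
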